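\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\Hy}{\mathbb H}
\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathcal C}
\newcommand{\FF}{\mathcal F}
\newcommand{\GG}{\mathcal G}
\newcommand{\til}{\widetilde}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Lim}{\operatorname{Lim}}

\begin{document}

\title[Cannon--Thurston maps without model manifolds]
{Ending Laminations and Cannon--Thurston Maps without Model Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{57K32, 30F40 (Primary); 20F67 (Secondary)}

\begin{abstract}
Mj proved that a closed surface Kleinian group without parabolics has a
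Cannon--Thurston map, and that the ending laminations determine which points
this map identifies. We give short proofs of both statements. The second
follows from the first by one intersection argument. The first needs only the
classical theory of pleated surfaces and convex cores.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Statement of Results}
Let $S$ be a closed orientable hyperbolic surface. Let $G=\pi_1(S)$ act on
$\Hy^3$ through a discrete faithful representation into $PSL_2(\mathbb C)$
without parabolics. Put $M=\Hy^3/G$, and let $i:\Hy^2=\til S\to\Hy^3$ be a
continuous equivariant map. The following is due to Cannon and Thurston for
fiber groups, and to Minsky in general.

\begin{theorem}[\cite{CT,Min94}]\label{bdd}
If the injectivity radius of $M$ has a positive lower bound, then $i$ extends
continuously to the circle at infinity, and the identifications made by the
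extension are those given by the ending laminations.
\end{theorem}

Punctured torus groups were treated by McMullen \cite{McM}, and punctured
surface groups of bounded geometry by Bowditch \cite{Bow}. Mj removed the
hypothesis on injectivity radius from Theorem \ref{bdd}. He constructed the
extension in \cite{Mj-a} and found its point preimages in \cite{Mj-b}.

\begin{theorem}[{\cite[Theorem 1.3]{Mj-b}}]\label{main}
Let $G$ and $i$ be as above.
\begin{enumerate}
\item The map $i$ has a continuous extension $\hat i:\D^2\to\D^3$.
\item Its restriction $\partial i:S^1_\infty\to S^2_\infty$ identifies two
distinct points if and only if they are the end-points of a leaf, or vertices
of a complementary ideal polygon, of the lift of an ending lamination of $M$.
Each fiber with more than one point consists of the end-points of one such leaf
or the vertices of one such polygon.
\end{enumerate}
\end{theorem}

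This paper gives a new proof of both parts of Theorem \ref{main}, using no
result from \cite{Mj-a} or \cite{Mj-b}. In \cite{Mj-b}, part (1) is quoted and
the work lies in part (2). A reader who likewise takes part (1) as known may
stop at the end of Section \ref{closed}.

\subsection{Outline and Applications}

\noindent{\bf The earlier proof:}
Mj's arguments start from the bi-Lipschitz model manifold of
\cite{Min10,BCM}. The model is cut into split blocks and given an electric
metric, and quasiconvex ladders are built in that metric. Part (2) comes from a
study of quasigeodesic rays in ladders. We use none of these constructions.

\medskip
\noindent{\bf Scheme of proof of part (2):}
Leaves of an ending lamination are collapsed because they are limits of curves
whose geodesics exit an end. For the converse, let $m$ be a geodesic whose two
end-points map to one point $q$.

Step 1) Join each point of $i(m)$ to $q$ by a geodesic ray. Continuity of
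$\hat i$ forces these rays to exit one end of $M$ uniformly
(Lemma \ref{cone}).

Step 2) Suppose a leaf $\ell$ of the lamination of that end crosses $m$. The
axes that approximate $\ell$ must pierce the cone formed by the rays. Hence the
end-points of $\ell$ also map to $q$ (Proposition \ref{same}).

Step 3) Some translate $g\ell$ with $g\ne1$ crosses $m$ too, so $g$ fixes $q$.
This contradicts Step 1.

\medskip
\noindent{\bf Scheme of proof of part (1):}
Here we must find exiting rays without knowing $\hat i$.

Step 4) If each end has a continuous family of uniformly exiting rays, then the
rays issuing from a distant lift of a fixed closed geodesic form a small
separating wall. Such walls force continuity (Proposition \ref{walls}).

Step 5) For a degenerate end we find a path in the curve graph along which the
convex hulls of the complementary subsurface groups have summable visual
diameters. Each point of $\Hy^2$ selects a chain of these hulls. The limit of
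the chain is the end-point of its ray (Proposition \ref{rays}).

\medskip
\noindent{\bf Sources of the ideas:}
The plan of showing that crossing leaves have one image, and then using
recurrence, is that of \cite{Mj-b}; our cone replaces the ladder there.
Lemma \ref{cone} is a uniform form of the known fact that multiple points of
$\partial i$ are not conical; see \cite{JKLO} for this fact and its history,
and \cite{LM} for exiting rays. Bounding the hull of a subsurface group through
its pleated boundary is the idea behind graph quasiconvexity in \cite{Mj-a}.
Leininger, Mj and Schleimer \cite{LMS} follow the complementary regions
containing a point as a curve moves in the curve complex, and they form
neighborhood bases from lifts of a filling geodesic. Brock \cite{Br} counts
short curves along an interpolation of surfaces, and distance in $M$ is
compared with curve graph distance in \cite{BB}. Step 4 adapts the shrinking
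separating sets of \cite{CT}, and our families of rays resemble the end-point
maps of quasigeodesic flows \cite{Cal,Fr}.

\medskip
\noindent{\bf Application:}
The limit set of $G$ is $\partial i(S^1_\infty)$, so it is locally connected.
This theorem of \cite{Mj-a} is therefore independent of the Ending Lamination
Theorem and its proof.

\medskip
\noindent{\bf Organization of the paper:}
Section \ref{prelim} states the classical results we need and proves a
topological lemma. Sections \ref{lamns} and \ref{closed} deduce part (2) from
part (1). Section \ref{exist}, which does not use them, proves part (1).
Appendix \ref{cusps} adapts the proof of part (2) to simply degenerate groups
with cusps.

\section{Preliminaries}\label{prelim}

\subsection{Hyperbolic Space}
We regard $\D^3=\Hy^3\cup S^2_\infty$ as the Klein ball centered at a point
$o\in\Hy^3$. We write $d$ for hyperbolic distance and $\diam_o$ for Euclidean
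diameter. Geodesics are straight, so a segment depends continuously on its
end-points in $\D^3$, and passing to the convex hull preserves $\diam_o$. A
point at distance $D$ from $o$ has norm $\tanh D$, and a half-space at distance
$D$ has diameter $2/\cosh D$. Hence:
\begin{itemize}
\item[(K1)] A convex set at distance at least $D$ from $o$ has
$\diam_o\le 4e^{-D}$.
\item[(K2)] A set that meets $S^2_\infty$ and has $\diam_o\le\eta<1$ is at
distance at least $\tanh^{-1}(1-\eta)$ from $o$.
\end{itemize}

A {\bf curve} is a simple closed geodesic on $S$, or its free homotopy class.
If $\alpha$ is a closed geodesic on $S$, then $\alpha^*$ is the corresponding
closed geodesic in $M$. If $\lambda\subset\Hy^2$ is a lift of $\alpha$, then
$\lambda^*\subset\Hy^3$ is the axis of its stabilizer. It is at finite
Hausdorff distance from $i(\lambda)$. Two geodesics in $\Hy^2$ {\bf cross} if
they meet transversely.

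\subsection{Ends}

\begin{theorem}[Thurston \cite{Th}, Bonahon \cite{Bon}; see also \cite{Can93}]
\label{ends}
The manifold $M$ is homeomorphic to $S\times\R$, compatibly with the marking.
Each end is of one of two types.
\begin{itemize}
\item[(a)] A {\bf geometrically finite} end is compactified by $\Omega/G$,
where the open disk $\Omega$ is an invariant component of the domain of
discontinuity. Distance to the convex core tends to infinity in such an end.
\item[(b)] For a {\bf degenerate} end there are curves $\alpha_n$ such that the
$\alpha_n^*$ exit the end, that is, eventually lie in each neighborhood of it.
The $\alpha_n$ can be chosen to have a Hausdorff limit containing the
{\bf ending lamination} $\Lambda$ of the end. Every half-leaf of $\Lambda$ is
dense in $\Lambda$, and the complementary regions of its lift
$\til\Lambda\subset\Hy^2$ are finite-sided ideal polygons.
\end{itemize}
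\end{theorem}

Lifting the product structure gives coordinates
$(\pi,h):\Hy^3\to\Hy^2\times\R$. The projection $\pi$ is equivariant and the
{\bf height} $h$ is invariant. We call the ends positive and negative according
to the sign of $h$. Any two choices of $i$ are a bounded distance apart, so we
may take $i(x)=(x,0)$. Compactness of $S$ gives:
\begin{itemize}
\item[(H1)] Each of $|h(z)|$ and $d(z,i(\Hy^2))$ is bounded in terms of the
other.
\item[(H2)] $d(\pi(z),x)$ is bounded in terms of $d(z,i(x))$.
\end{itemize}
For $x\in\Hy^2$ and $q\in S^2_\infty$, let $r_{x,q}:[0,\infty)\to\Hy^3$ be the
unit speed geodesic ray from $i(x)$ to $q$.

\subsection{A Crossing Lemma}
A path $c:\R\to\Hy^3$ {\bf runs across} a geodesic $\lambda\subset\Hy^2$ if the
signed distance from $\pi(c(s))$ to $\lambda$ tends to $+\infty$ at one end of
$\R$ and to $-\infty$ at the other.

\begin{lemma}\label{cross}
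Let $F:\lambda\times[a,b]\to\Hy^3$ be continuous, with $d(\pi F(x,t),x)$
bounded. Suppose $c$ runs across $\lambda$ and
\[
h(F(x,a))<h(c(s))<h(F(x,b))\qquad\text{for all }x\in\lambda,\ s\in\R .
\]
Then $c$ meets the image of $F$.
\end{lemma}

\begin{proof}
Identify $\lambda$ with $\R$ by arclength. Let $u$ be the nearest point
projection of $\Hy^2$ to $\lambda$, and $v$ the signed distance to $\lambda$.
The coordinates $(u\pi,v\pi,h)$ identify $\Hy^3$ with $\R^3$, and both
$u\pi F(x,t)-x$ and $v\pi F(x,t)$ are bounded. Consider the map
\[
[-x_0,x_0]\times[-s_0,s_0]\times[a,b]\to\R^3,\qquad
(x,s,t)\mapsto F(x,t)-c(s).
\]
Choose $s_0$ large, and then $x_0$ large. For $j=1,2,3$, the $j$th coordinate
of this map has opposite signs on the $j$th pair of faces of the box. By the
Poincar\'e--Miranda form of Brouwer's theorem, the map has a zero.
\end{proof}

\subsection{Surfaces and Convex Hulls}\label{surf}
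This subsection is used only in Section \ref{exist}. A {\bf Lipschitz surface}
is a $1$-Lipschitz map $f:X\to M$ respecting markings, where $X$ is a marked
hyperbolic structure on $S$.

\begin{theorem}\label{lip}
\begin{enumerate}
\item If $\alpha,\alpha'$ are equal or disjoint curves, then the image of some
Lipschitz surface contains $\alpha^*$ and $\alpha'^*$.
\item For any curves $\alpha,\alpha'$ there are a continuous path $X_t$,
$0\le t\le1$, in Teichm\"uller space and Lipschitz surfaces $f_t:X_t\to M$ with
$\alpha^*\subset f_0(X_0)$ and $\alpha'^*\subset f_1(X_1)$.
\end{enumerate}
\end{theorem}

Part (1) is the existence of pleated surfaces \cite{Th,CEG}. Part (2) is
Canary's interpolation of simplicial hyperbolic surfaces \cite[\S5]{Can96},
followed by uniformization and the Ahlfors--Schwarz lemma; see
\cite[Theorem 4.6 and the proof of Lemma 4.2]{Br}.

A {\bf region} of a curve $\beta$ is the closure $V$ of a component of the
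complement of the lifts of $\beta$ in $\Hy^2$. Its stabilizer $G_V$ acts
cocompactly on $V$, and is a nonabelian free subgroup of infinite index in $G$.
Let $\Lim(V)\subset S^2_\infty$ be the limit set of $G_V$, and let
$CH(V)\subset\Hy^3$ be the convex hull of $\Lim(V)$.

\begin{theorem}\label{core}
\begin{enumerate}
\item $CH(V)/G_V$ is compact. Hence $\Lim(V)$ is equivariantly homeomorphic to
the Cantor set $\partial_\infty V\subset S^1_\infty$.
\item In its path metric, $\partial CH(V)/G_V$ is a closed connected hyperbolic
surface of Euler characteristic $2\chi(V/G_V)\ge2\chi(S)$.
\end{enumerate}
\end{theorem}

Part (1) holds for every finitely generated subgroup of infinite index in $G$,
by the covering theorem of Thurston and Canary \cite{Can96}. Part (2) is
Thurston's theorem on the boundary of a convex core \cite{Th,EM}. As usual, if
$CH(V)$ lies in a plane then $\partial CH(V)$ means its double.

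\section{Laminations}\label{lamns}

In this section and the next we assume that $\hat i$ exists. It is equivariant,
and $\partial i$ takes its values in the limit set of $G$. We keep the
following term from \cite{Mj-b}.

\begin{defn}
A geodesic $m\subset\Hy^2$ is a {\bf CT leaf} if its two end-points have the
same image under $\partial i$. We denote that image by $q(m)$.
\end{defn}

\subsection{Leaves of Ending Laminations are CT Leaves}

\begin{prop}\label{forward}
Let $\Lambda$ and $\alpha_n$ be as in Theorem \ref{ends}(b), and let $\ell$ be
a leaf of $\til\Lambda$. Then $\ell$ is a CT leaf. There are lifts $\lambda_n$
of $\alpha_n$ such that $\lambda_n\to\ell$ and the axes $\lambda_n^*$ shrink to
the point $q(\ell)$ in $\D^3$.
\end{prop}

\begin{proof}
Lifts $\lambda_n\to\ell$ exist because the limit of the $\alpha_n$ contains
$\Lambda$. The map $\partial i$ sends the end-points of $\lambda_n$ to those of
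$\lambda_n^*$. So the $\lambda_n^*$ converge to the segment joining the images
of the end-points of $\ell$. They also leave every compact subset of $\Hy^3$,
so this segment is a point.
\end{proof}

It follows that all vertices of a complementary polygon have the same image.

\subsection{Cones over CT Leaves}
The {\bf cone} over a CT leaf $m$ is the union of the rays $r_{x,q(m)}$,
$x\in m$.

\begin{lemma}[Cones exit an end]\label{cone}
Let $m$ be a CT leaf and $q=q(m)$. As $t\to\infty$, either
$h(r_{x,q}(t))\to+\infty$ uniformly in $x\in m$, or $h(r_{x,q}(t))\to-\infty$
uniformly in $x\in m$.
\end{lemma}

\begin{proof}
Each set $m\times[T,\infty)$ is connected, so it is enough to show that
$|h(r_{x,q}(t))|\to\infty$ uniformly. If this fails, there are $x_n\in m$,
$t_n\to\infty$ and $g_n\in G$ such that the points $g_nr_{x_n,q}(t_n)$ stay in
a compact subset of $\Hy^3$. Their distance from $i(g_nx_n)$ is $t_n$, so after
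passing to a subsequence $g_nx_n\to\xi\in S^1_\infty$.

The point $g_nx_n$ lies on the geodesic $g_nm$. So, along a further
subsequence, one end-point of $g_nm$ converges to $\xi$. The image of that
end-point is $g_nq$. By continuity of $\hat i$, both $i(g_nx_n)$ and $g_nq$
converge to $\partial i(\xi)$. The rays $g_nr_{x_n,q}$ joining them therefore
shrink to $\partial i(\xi)$, although they all meet a fixed compact subset of
$\Hy^3$. This is a contradiction.
\end{proof}

\begin{cor}\label{end}
If $q=q(m)$ for a CT leaf $m$, then all geodesic rays to $q$ exit the same end
of $M$. This end is degenerate, and no nontrivial element of $G$ fixes $q$.
\end{cor}

\begin{proof}
Any two rays to $q$ stay a bounded distance apart, so the first claim follows
from Lemma \ref{cone}. Since $q$ is a limit point, such a ray projects into a
bounded neighborhood of the convex core. It therefore cannot exit a
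geometrically finite end. Finally, a ray to a fixed point of a loxodromic is
asymptotic to its axis, so it has bounded height.
\end{proof}

\section{Closed Surfaces}\label{closed}

\subsection{Crossing Leaves}
Fix a CT leaf $m$, and put $q=q(m)$. Let $\Lambda$ be the ending lamination of
the end given by Corollary \ref{end}. By symmetry, assume that this is the
positive end.

\begin{prop}\label{same}
If a leaf $\ell$ of $\til\Lambda$ crosses $m$, then $q(\ell)=q$.
\end{prop}

\begin{proof}
Take $\lambda_n\to\ell$ as in Proposition \ref{forward}. Fix $n$ so large that
$\lambda_n$ crosses $m$ and $h>0$ on $\lambda_n^*$. By periodicity, $h$ is
bounded on $\lambda_n^*$, and $\pi(\lambda_n^*)$ follows $\lambda_n$ at bounded
distance. Thus $\lambda_n^*$ runs across $m$.

Put $F(x,t)=r_{x,q}(t)$ on $m\times[0,T]$. Its bottom edge has height $0$. For
large $T$ its top edge is higher than all of $\lambda_n^*$, by
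Lemma \ref{cone}. By (H2) and Lemma \ref{cross}, the axis $\lambda_n^*$
contains a point $z_n$ of some ray $r_{x_n,q}$ with $x_n\in m$.

Now let $n\to\infty$. Then $z_n\to q(\ell)$, by Proposition \ref{forward}.
Along a subsequence, $x_n$ converges to a point or an end-point $x$ of $m$. So
$q(\ell)$ lies on the segment from $\hat i(x)$ to $q$. In either case $q$ is
the only point of $S^2_\infty$ on that segment.
\end{proof}

\begin{cor}\label{nocross}
No leaf of $\til\Lambda$ crosses $m$.
\end{cor}

\begin{proof}
Suppose a leaf $\ell$ does. Half-leaves are dense in $\Lambda$, so there are
distinct $g_k\in G$ with $g_k\ell\to\ell$. Hence $g\ell$ crosses $m$ for some
$g\ne1$. Applying Proposition \ref{same} to $\ell$ and to $g\ell$ gives
$gq=gq(\ell)=q(g\ell)=q$. This contradicts Corollary \ref{end}.
\end{proof}

\subsection{The Main Theorem: Point Preimages}

\begin{proof}[Proof of Theorem \ref{main}(2), assuming part (1)]
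One direction is Proposition \ref{forward}. For the other, let
$E=(\partial i)^{-1}(q)$ have at least two points. The end in
Corollary \ref{end} depends only on $q$; let $\Lambda$ be its ending
lamination. By Corollary \ref{nocross}, no leaf of $\til\Lambda$ crosses a
geodesic joining two points of $E$. So the convex hull of $E$ is a leaf, or
else lies in the closure of one complementary polygon. In the second case $E$
contains every vertex of that polygon, by Proposition \ref{forward}.
\end{proof}

The argument covers simply and doubly degenerate groups together.

\section{Existence of the Cannon--Thurston Map}\label{exist}

\subsection{Walls}

\begin{defn}
An {\bf exiting map} for the positive end is a continuous equivariant map
$p:\Hy^2\to S^2_\infty$ such that $h(r_{x,p(x)}(t))\to+\infty$ as $t\to\infty$,
uniformly in $x\in\Hy^2$. For the negative end we require the limit $-\infty$.
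\end{defn}

\begin{prop}\label{walls}
If both ends have exiting maps $p_\pm$, then $i$ extends continuously to
$\D^2$.
\end{prop}

\begin{proof}
Define $\Phi:\Hy^2\times\R\to\Hy^3$ by $\Phi(x,\pm t)=r_{x,p_\pm(x)}(t)$ for
$t\ge0$. For each $D$ there is $R(D)$ such that
\begin{equation}\label{proper}
d(\Phi(x,t),i(y))\le D\quad\Longrightarrow\quad d(x,y)\le R(D).
\end{equation}
Indeed, the hypothesis bounds the height of $\Phi(x,t)$ by (H1). This bounds
$|t|$, hence $d(i(x),i(y))$, and hence $d(x,y)$ by (H2).

Choose finitely many closed geodesics that cut $S$ into disks, and let $\FF$ be
the set of their lifts. Choose $x_0$ on none of these lifts, and put
$o=i(x_0)$. For $\lambda\in\FF$ define the {\bf wall}
$W_\lambda=\Phi(\lambda\times\R)$. The Hausdorff distance between $i(\lambda)$
and $\lambda^*$ has a bound $Q$ independent of $\lambda\in\FF$. So each point
of $W_\lambda$ is joined to $\lambda^*$ by part of a ray in $W_\lambda$
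followed by a segment of length at most $Q$. By \eqref{proper}, these rays,
these segments and $\lambda^*$ all recede uniformly from $o$ as
$d(x_0,\lambda)\to\infty$. By (K1),
\[
\diam_o(W_\lambda\cup\lambda^*)\to0\qquad\text{as }d(x_0,\lambda)\to\infty .
\]

Let $\xi\in S^1_\infty$ and $0<\eta<1$. The ray $[x_0,\xi)$ crosses infinitely
many lines of the locally finite family $\FF$. Choose such a line $\lambda$ so
far out that $d(x_0,\lambda)>R(0)$ and that $W_\lambda$ lies in the Euclidean
ball $B$ of radius $\eta$ about an end-point of $\lambda^*$. Let $U$ be the set
of $y\in\Hy^2$ that are separated from $x_0$ by $\lambda$ and satisfy
$d(y,\lambda)>R(0)$. We claim that $i(U)\subset B$.

Suppose $y\in U$ and $i(y)\notin B$. Join $o$ to $i(y)$ by a path in
$\Hy^3\setminus B$. Extend it at both ends by the images under $i$ of the rays
from $x_0$ and $y$ that lead directly away from $\lambda$. The extensions miss
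$W_\lambda$ by \eqref{proper}. We obtain a path of bounded height that runs
across $\lambda$ and misses $W_\lambda$. This contradicts Lemma \ref{cross},
applied to $\Phi$ on $\lambda\times[-T,T]$ for large $T$.

The set $U$ contains all points of $\Hy^2$ near $\xi$, and $\eta$ was
arbitrary. So $i$ has a limit at each $\xi\in S^1_\infty$, and these limits
define a continuous extension.
\end{proof}

A geometrically finite end has an exiting map: any equivariant homeomorphism
$p:\Hy^2\to\Omega$ will do. Indeed, for $x$ in a compact fundamental domain the
rays converge uniformly to points of a compact subset of $\Omega$. It remains
to treat a degenerate end, which we take to be the positive one. From now on,
\emph{bounded} means bounded independently of the curves, regions and Lipschitz
surfaces involved.

\subsection{Cells}
By an area bound, there is $L$ such that each point of each hyperbolic surface
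homeomorphic to $S$ lies on an essential simple loop of length less than $L$.

The {\bf $\epsilon$-thin part} of a manifold is the set of points on essential
loops of length at most $\epsilon$. Fix $\epsilon<1/4$ with $3\epsilon$ below
the Margulis constants in dimensions two and three. Call the components of the
$3\epsilon$-thin part of $M$ {\bf tubes}. They are compact, since there are no
parabolics. As $\epsilon\to0$, their distance from the boundaries of the
Margulis tubes containing them tends uniformly to infinity \cite{BM}. So we may
assume that any loop of length less than $L+4$ that meets a tube is homotopic
to a power of its core.

A {\bf cell} is a tube, or a closed ball of radius $2$ about a point of a fixed
maximal $1$-separated subset of $M$. The cells are compact and path connected,
and they form a locally finite cover of $M$. Every set of diameter at most $1$
lies in a cell.

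\begin{lemma}\label{count}
The number of curves represented by loops of length less than $L$ that meet a
given cell is bounded, independently of the cell.
\end{lemma}

\begin{proof}
If the cell is a tube, or a ball whose center lies in a tube, these loops are
homotopic to powers of one element. Curves are primitive, so there is at most
one such curve. For any other ball, a lift of the center has a
$3\epsilon$-separated orbit. Each curve in question is represented by an
element that moves this lift less than $L+4$, and volume bounds the number of
these elements.
\end{proof}

The first part of the next lemma is the usual bounded diameter lemma.

\begin{lemma}\label{cover}
Each of the following is covered by a bounded number of cells:
\begin{enumerate}
\item the closed $\epsilon$-neighborhood of the image of a Lipschitz surface;
\item the image of $\partial CH(V)$ in $M$, for any region $V$ of any curve
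$\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
In both cases we have a $1$-Lipschitz map $f:\Sigma\to M$ from a closed
hyperbolic surface of bounded genus. The $\epsilon$-thin part of $\Sigma$
consists of boundedly many annuli, and the rest is covered by boundedly many
disks of radius $\epsilon$. The $\epsilon$-neighborhood of the image of a disk
has diameter at most $4\epsilon$, so it lies in a cell. If an annulus is
essential in $M$, the $\epsilon$-neighborhood of its image is connected and
$3\epsilon$-thin, so it lies in a tube. This proves (1).

For (2) we must also consider the annuli that are null-homotopic in $M$. We
show that their images lie within $\epsilon$ of $\beta^*$. This suffices, by
(1) and Theorem \ref{lip}(1).

A point of such an annulus lies on a simple loop of length at most $\epsilon$
that is essential in $\Sigma$ and lifts to a simple closed curve
$c\subset\partial CH(V)$. The curve $c$ divides the sphere
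$\partial CH(V)\cup\Lim(V)$ into two disks. Both meet $\Lim(V)$, because the
loop is essential in $\Sigma$. By Theorem \ref{core}(1), this partitions
$\partial_\infty V$ into two nonempty closed sets. Take a closest pair of
points in $S^1_\infty$, one from each set. They bound a complementary interval
of $\partial_\infty V$, so they are the end-points of a side $\lambda$ of $V$.

Thus $c$ separates the end-points of $\lambda^*$ in the sphere. It follows that
$\lambda^*$ meets the convex hull of $c$. Otherwise an open Euclidean
half-space would contain the closure of $\lambda^*$ and miss $c$, and such a
half-space meets a convex sphere in a connected set. The convex hull of $c$ has
hyperbolic diameter at most $\epsilon$, and $\lambda^*$ is a lift of $\beta^*$.
This completes the proof.
\end{proof}

\subsection{The Level of a Curve}
A {\bf chain} is a sequence of cells in which consecutive terms meet. For
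distinct $z,z'\in M$, let $\delta(z,z')$ be the least number of cells in a
chain from $z$ to $z'$. This defines a metric $\delta\le d+1$ whose bounded
sets are relatively compact. A connected set covered by $w$ cells has
$\delta$-diameter at most $w$. So the sets in Lemma \ref{cover} have bounded
$\delta$-diameter.

Take shortest chains joining cells farther and farther out in the two ends.
Each uses one of the finitely many cells that meet $S\times\{0\}$. By local
finiteness, a subsequence converges to a chain $(A_n)_{n\in\Z}$ all of whose
finite subchains are shortest. The cells $A_n$ exit the positive end as
$n\to+\infty$ and the negative end as $n\to-\infty$, and
\begin{equation}\label{line}
\delta(z,z')\ge|n-n'|-1\qquad\text{for }z\in A_n,\ z'\in A_{n'} .
\end{equation}
The union of the $A_n$ contains a proper path joining the two ends. A Lipschitz
surface is homologous to $S\times\{0\}$, so \emph{every Lipschitz surface meets
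some $A_n$.}

For each curve $\beta$, choose a Lipschitz surface whose image $P_\beta$
contains $\beta^*$. Choose an integer $\nu(\beta)$, the {\bf level} of $\beta$,
such that $P_\beta$ meets $A_{\nu(\beta)}$. Since $P_\beta$ is connected and
has bounded $\delta$-diameter, a sequence $\beta_k^*$ exits the positive end if
and only if $\nu(\beta_k)\to+\infty$.

\begin{lemma}\label{level}
There is a constant $K$ such that, for every curve $\beta$:
\begin{enumerate}
\item $|\nu(\beta)-n|\le K$ if $A_n$ meets a Lipschitz surface containing
$\beta^*$, or meets a loop of length less than $L$ representing $\beta$;
\item $|\nu(\beta)-\nu(\beta')|\le K$ if $\beta'$ is a curve disjoint from
$\beta$;
\item $d(i(\Hy^2),CH(V))\ge\nu(\beta)-K$ for every region $V$ of $\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By \eqref{line} and Lemma \ref{cover}(1), it is enough to bound
$\delta(A_n,\beta^*)$. For a Lipschitz surface, Lemma \ref{cover}(1) does this.
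For a loop, a point of $A_n$ has a lift $z$ with $d(z,gz)<L$ for some $g$
representing $\beta$. At distance $\rho$ from the axis of $g$ we have
\[
\sinh^2\bigl(d(z,gz)/2\bigr)=a\cosh^2\rho+b\sinh^2\rho ,
\]
where $a,b\ge0$ depend only on $g$. So if $z$ moves straight toward the axis,
then within a bounded distance it reaches either the axis or a point with
displacement at most $3\epsilon$. In the second case the rest of its path to
the axis projects into one tube.

(2) Apply (1) to a Lipschitz surface containing both geodesics, and enlarge
$K$.

(3) We may assume that $n=\nu(\beta)\ge0$. Let $Y$ and $Y'$ be the images in
$M$ of $CH(V)$ and $\partial CH(V)$. The set $Y$ is compact and contains
$\beta^*$. Its frontier lies in $Y'$, because $\Hy^3\to M$ is an open map. The
set
\[
P_\beta\cup A_n\cup A_{n+1}\cup\cdots
\]
is connected and unbounded and meets $Y$, so it meets $Y'$. Both $P_\beta$ and
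$Y'$ have bounded $\delta$-diameter. By \eqref{line},
$\delta(A_0,Y')\ge n-O(1)$. Since $S\times\{0\}$ is compact and $\delta\le d+1$,
we conclude that
\[
d(i(\Hy^2),\partial CH(V))\ge n-O(1).
\]
Now $CH(V)$ contains no full $G$-orbit, since $G_V$ acts cocompactly on it and
has infinite index. So the connected set $i(\Hy^2)$ is not contained in
$CH(V)$. Its distance to $CH(V)$ therefore equals its distance to
$\partial CH(V)$.
\end{proof}

\subsection{A Path of Curves}
Let $\CC$ be the curve graph of $S$, in which disjoint curves are adjacent.
Distance in $\CC$ is bounded in terms of intersection number
\cite[Lemma 2.1]{MM}. So, by the collar lemma, there is $J$ such that two
curves of length less than $L$ on the same hyperbolic surface are at distance
at most $J$ in $\CC$.

\begin{prop}\label{path}
There is a path $\beta_0,\beta_1,\dots$ in $\CC$ with
$\sum_k e^{-\nu(\beta_k)}<\infty$.
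\end{prop}

\begin{proof}
Define a graph $\GG$ as follows. Its vertices are the curves represented by
loops of length less than $L$ that meet some $A_n$. Two vertices are adjacent
if their distance in $\CC$ is at most $J$. By Lemmas \ref{count} and
\ref{level}(1), the number of vertices at each level is uniformly bounded. By
Lemma \ref{level}(2), the level changes by at most $JK$ along an edge. In
particular, $\GG$ is locally finite.

The positive end is degenerate, so there are curves $\alpha_j$ with
$\nu(\alpha_j)\to+\infty$. Apply Theorem \ref{lip}(2) to $\alpha_1$ and
$\alpha_j$. Each $f_t$ sends some point of $X_t$ into some $A_n$. A short
simple loop through that point gives a vertex of $\GG$ with length less than
$L$ on $X_t$. Hence the open sets
\[
\{t:\operatorname{length}_{X_t}(\gamma)<L\},\qquad
\gamma\text{ a vertex of }\GG,
\]
cover $[0,1]$. Distinct vertices whose sets overlap are adjacent. So a path in
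$\GG$ joins the vertices found for $t=0$ and $t=1$. By Lemma \ref{level}(1),
this path starts at level at most $n_0=\nu(\alpha_1)+2K$ and ends at level at
least $\nu(\alpha_j)-2K$.

For large $j$, keep the part of the path after its last vertex of level at most
$n_0$, and erase loops. We obtain arbitrarily long injective paths in
$\{\nu>n_0\}$, all starting in the finite set of vertices with
$n_0<\nu\le n_0+JK$. By K\"onig's lemma, there is an infinite injective path
$\gamma_0,\gamma_1,\dots$ in $\{\nu>n_0\}$. It visits each level boundedly
often, so $\sum_k e^{-\nu(\gamma_k)}<\infty$. Join each $\gamma_k$ to
$\gamma_{k+1}$ by a path of length at most $J$ in $\CC$. By
Lemma \ref{level}(2), this multiplies the sum by at most $Je^{JK}$.
\end{proof}

\subsection{The Main Theorem: Existence}

\begin{prop}\label{rays}
A degenerate end has an exiting map.
\end{prop}

\begin{proof}
Suppose $V$ and $V'$ are intersecting regions of equal or disjoint curves.
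Their sides do not cross, so some side $\lambda$ of one lies in the other. The
stabilizer of $\lambda$ preserves both regions. Hence $CH(V)$ and $CH(V')$
intersect: both contain $\lambda^*$.

Take the path $(\beta_k)$ of Proposition \ref{path}. For $x\in\Hy^2$, let
$Z_k(x)$ be the closed convex hull in $\D^3$ of
\[
\bigcup\{CH(V): x\in V,\ V\text{ a region of }\beta_j\text{ for some }j\ge k\}.
\]
Each $j$ contributes one or two hulls, and hulls with equal or consecutive
indices intersect. By (K1) and Lemma \ref{level}(3), for \emph{every} center
$o\in i(\Hy^2)$,
\begin{equation}\label{small}
\diam_o Z_k(x)\le\eta_k:=8\sum_{j\ge k}e^{K-\nu(\beta_j)},
\qquad\text{and }\eta_k\to0 .
\end{equation}
The compact sets $Z_k(x)$ are nested and meet $S^2_\infty$. They therefore
shrink to one point $p(x)\in S^2_\infty$, and $p$ is equivariant.

Fix $k$ and $x$. If $y$ is close enough to $x$, then $x$ and $y$ lie in a
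common region of $\beta_k$. So $Z_k(x)$ meets $Z_k(y)$, and the Euclidean
distance from $p(x)$ to $p(y)$ is at most $2\eta_k$. Thus $p$ is continuous.

Finally, let $H>0$. By \eqref{small} and (K2), the distance from $Z_k(x)$ to
$i(\Hy^2)$ tends to infinity with $k$, uniformly in $x$. By (H1), we may fix
$k$ so that $|h|>H$ on the $1$-neighborhood of $Z_k(x)\cap\Hy^3$ for all $x$,
and also $h>0$ on $\beta_k^*$. That neighborhood is connected and contains a
lift of $\beta_k^*$, so $h>H$ on it.

The regions of $\beta_k$ fall into at most two $G$-orbits, and each is
cocompact under its stabilizer. So there is $D$, independent of $x$, such that
$Z_k(x)$ contains a point within $D$ of $i(x)$. The ray from that point to
$p(x)$ lies in $Z_k(x)$, by convexity. After a time depending only on $D$, the
asymptotic ray $r_{x,p(x)}$ stays within distance $1$ of it, and hence above
height $H$.
\end{proof}

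Propositions \ref{walls} and \ref{rays} give Theorem \ref{main}(1). With
Section \ref{closed}, this completes the proof of Theorem \ref{main}.

\appendix
\section{Surfaces with Cusps}\label{cusps}

The cone argument also proves the theorem of Das and Mj on simply degenerate
punctured surface groups \cite[Appendix]{Mj-b}. Section \ref{exist} treats only
closed surfaces, so here we quote the existence of $\hat i$ from \cite{Mj-a},
as they do. We do not treat doubly degenerate groups with cusps.

\begin{theorem}
Let $S$ be a hyperbolic surface of finite area. Let $G=\pi_1(S)$ act on $\Hy^3$
as a simply degenerate group whose parabolics are exactly the peripheral
elements, and let $\Lambda$ be the ending lamination. Then $\partial i$
identifies two distinct points if and only if they are the end-points of a leaf
of $\til\Lambda$, or ideal boundary points of one complementary region.
\end{theorem}

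\begin{proof}
We use the relative form of Theorem \ref{ends} \cite{Th,Bon}. It gives
$M=S\times\R$, with cusps $(S\setminus S_0)\times\R$ for a compact subsurface
$S_0$. The geodesics $\alpha_n^*$ lie in $S_0\times\R$ and exit its positive
end, and the negative end is geometrically finite. The lamination $\Lambda$ is
compact, and its complementary regions in $S$ are ideal polygons with at most
one puncture. In upper half-space coordinates on each cusp, we may take
$i(u,w)=(u,0,w)$ and $\pi(u,v,w)=(u,w)$. Then (H2) still holds, and $i(\Hy^2)$
lies within a bounded distance of the convex hull of the limit set.

Proposition \ref{forward} is unchanged. The vertices of a lifted punctured
polygon accumulate at a parabolic point, which has the same image by
continuity.

Conversely, let $m$ be a CT leaf, let $q=q(m)$, and let $H$ be large. The proof
of Lemma \ref{cone} gives $T$ such that no point $r_{x,q}(T)$, $x\in m$,
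projects into the compact set $S_0\times[-H,H]$. The cone stays within a
bounded distance of the convex hull, so its projection also avoids
$S_0\times(-\infty,-H]$. Hence each $r_{x,q}(T)$ lies over a cusp or above
height $H$.

In the proof of Proposition \ref{same}, take $H$ larger than every height on
$\lambda_n^*$. Prolong $F$ by moving each point $z$ of its top edge vertically
to height $\max\{h(z),H\}$. The points that move lie over cusps, so the added
strip misses $\lambda_n^*$. Lemma \ref{cross} therefore shows again that
$\lambda_n^*$ meets the cone, and Proposition \ref{same} follows as before.

Suppose a leaf $\ell$ crosses $m$. As in Corollary \ref{nocross}, there are
distinct elements $g_k$ fixing $q$ with $g_k\ell\to\ell$. The stabilizer of $q$
in $G$ is cyclic. Its generator fixes neither end-point of $\ell$, since no
half-leaf of $\Lambda$ exits a cusp or spirals onto a closed geodesic. So the
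translates $g_k\ell$ leave every compact set, a contradiction. Hence $m$ is a
leaf or lies in a complementary region.
\end{proof}

\begin{thebibliography}{JKLO16}

\bibitem[Bon86]{Bon} F. Bonahon, \emph{Bouts des vari\'et\'es hyperboliques de
dimension 3}, Ann. of Math. 124 (1986), 71--158.

\bibitem[Bow07]{Bow} B. H. Bowditch, \emph{The Cannon--Thurston map for
punctured-surface groups}, Math. Z. 255 (2007), 35--76.

\bibitem[Bro03]{Br} J. F. Brock, \emph{The Weil--Petersson metric and volumes
of 3-dimensional hyperbolic convex cores}, J. Amer. Math. Soc. 16 (2003),
495--535; arXiv:math/0109048.

\bibitem[BB11]{BB} J. F. Brock and K. Bromberg, \emph{Geometric inflexibility
and 3-manifolds that fiber over the circle}, J. Topol. 4 (2011), 1--38.

\bibitem[BCM12]{BCM} J. F. Brock, R. D. Canary and Y. N. Minsky, \emph{The
classification of Kleinian surface groups, II: The ending lamination
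conjecture}, Ann. of Math. 176 (2012), 1--149.

\bibitem[BM82]{BM} R. Brooks and J. P. Matelski, \emph{Collars in Kleinian
groups}, Duke Math. J. 49 (1982), 163--182.

\bibitem[Cal06]{Cal} D. Calegari, \emph{Universal circles for quasigeodesic
flows}, Geom. Topol. 10 (2006), 2271--2298.

\bibitem[Can93]{Can93} R. D. Canary, \emph{Ends of hyperbolic 3-manifolds},
J. Amer. Math. Soc. 6 (1993), 1--35.

\bibitem[Can96]{Can96} R. D. Canary, \emph{A covering theorem for hyperbolic
3-manifolds and its applications}, Topology 35 (1996), 751--778.

\bibitem[CEG87]{CEG} R. D. Canary, D. B. A. Epstein and P. Green, \emph{Notes
on notes of Thurston}, London Math. Soc. Lecture Note Ser. 111 (1987), 3--92.

\bibitem[CT07]{CT} J. W. Cannon and W. P. Thurston, \emph{Group invariant Peano
curves}, Geom. Topol. 11 (2007), 1315--1355.

\bibitem[EM87]{EM} D. B. A. Epstein and A. Marden, \emph{Convex hulls in
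hyperbolic space, a theorem of Sullivan, and measured pleated surfaces}, London
Math. Soc. Lecture Note Ser. 111 (1987), 113--253.

\bibitem[Fra15]{Fr} S. Frankel, \emph{Quasigeodesic flows and sphere-filling
curves}, Geom. Topol. 19 (2015), 1249--1262.

\bibitem[JKLO16]{JKLO} W. Jeon, I. Kapovich, C. Leininger and K. Ohshika,
\emph{Conical limit points and the Cannon--Thurston map}, Conform. Geom. Dyn.
20 (2016), 58--80.

\bibitem[LM18]{LM} C. Lecuire and M. Mj, \emph{Horospheres in degenerate
3-manifolds}, Int. Math. Res. Not. (2018); arXiv:1606.07185.

\bibitem[LMS11]{LMS} C. J. Leininger, M. Mj and S. Schleimer, \emph{The
universal Cannon--Thurston map and the boundary of the curve complex}, Comment.
Math. Helv. 86 (2011), 769--816.

\bibitem[MM99]{MM} H. A. Masur and Y. N. Minsky, \emph{Geometry of the complex
of curves I: Hyperbolicity}, Invent. Math. 138 (1999), 103--149.

\bibitem[McM01]{McM} C. T. McMullen, \emph{Local connectivity, Kleinian groups
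and geodesics on the blowup of the torus}, Invent. Math. 146 (2001), 35--91.

\bibitem[Min94]{Min94} Y. N. Minsky, \emph{On rigidity, limit sets, and end
invariants of hyperbolic 3-manifolds}, J. Amer. Math. Soc. 7 (1994), 539--588.

\bibitem[Min10]{Min10} Y. N. Minsky, \emph{The classification of Kleinian
surface groups, I: Models and bounds}, Ann. of Math. 171 (2010), 1--107.

\bibitem[Mj14a]{Mj-a} M. Mj, \emph{Cannon--Thurston maps for surface groups},
Ann. of Math. 179 (2014), 1--80.

\bibitem[Mj14b]{Mj-b} M. Mj, \emph{Ending laminations and Cannon--Thurston
maps}, with an appendix by S. Das and M. Mj, Geom. Funct. Anal. 24 (2014),
297--321; arXiv:math/0701725.

\bibitem[Thu80]{Th} W. P. Thurston, \emph{The geometry and topology of
three-manifolds}, Princeton University lecture notes, 1980.

\end{thebibliography}

\end{document}
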